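\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Rho}{\mathsf{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{im}}

\title{About Conformal Killing Fields with a Timelike Point\\ and the Lorentzian Lichnerowicz Conjecture}
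\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Lorentzian Lichnerowicz conjecture for every closed $C^\infty$ Lorentzian manifold of dimension $n\geq 4$ with a conformal Killing vector field $X$ that is timelike in at least one point. If such a manifold is not conformally flat, then its full conformal group preserves a smooth metric in the conformal class, and the stabiliser of $X$ is compact. We also obtain the conjecture for manifolds with a twistor spinor that is not of Brinkmann type. The proof uses tractor calculus to carry conformal flatness across a lamination by null hypersurfaces.
\end{abstract}

\section{Introduction}\label{Sec1}

A group of conformal transformations is called \emph{essential} if it preserves no smooth metric in the conformal class. By the theorem of Ferrand and Obata, the round sphere is the only closed Riemannian manifold with essential conformal group. In Lorentzian geometry there are many closed examples (cf.~\cite{F05}), and the \emph{Lorentzian Lichnerowicz conjecture} predicts that all of them are conformally flat (cf.~\cite{DAG91}, \cite[Conjecture~1]{DFMPZ}). This conjecture is a main motive for F.~Leitner's study \cite{L09} of twistor spinors with zeros, since the Dirac current of such a spinor is an essential conformal Killing vector field.

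For real-analytic metrics the conjecture was proved by Ch.~Frances and K.~Melnick for the identity component in dimension three \cite{FM23}, and by K.~Melnick and V.~Pecastaing for finite fundamental group \cite{MP22}. Also in the analytic category, conformal flatness follows from a causal conformal Killing field with a zero \cite{F07} and, on a closed manifold, from any locally essential conformal Killing field \cite{DFMPZ}. For smooth metrics there are results which require a large group or local homogeneity (cf.~\cite{P18,P23,LMZ26}). The basic obstacle in the smooth case is that dynamical arguments give conformal flatness only on an open subset. Without analyticity, curvature might reappear beyond its boundary.

In this article we remove this obstacle in all dimensions $n\geq4$ under one assumption: some conformal Killing field $X$ is timelike in some point. The field $X$ need not be essential or causal, and it need not have a zero. We show in Theorem~\ref{Main} that a closed smooth manifold with such a field is either conformally flat, or its full conformal group, including the discrete part, is inessential. In the second case the flow of $X$ is relatively compact. This settles \cite[Conjecture~1]{DFMPZ} for these manifolds and \cite[Conjecture~2]{DFMPZ} for all somewhere timelike vector fields. The isometry groups of closed manifolds with a somewhere timelike Killing field were studied by P.~Piccione and A.~Zeghib \cite{PZ14}.

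The idea of the proof is the following. A divergent sequence of conformal maps preserving $X$ produces a lamination by null hypersurfaces through the curved part of the manifold. Each leaf carries a parallel line of null tractors, which is an eigenline of the adjoint tractor of $X$. We show that a leaf on the border of a flat region, in which $X$ is timelike somewhere, must be isolated. Hence the metric is flat on the other side of the leaf as well.

The null hypersurfaces are conformal versions of Zeghib's geodesic foliations \cite{Z99}. Their local construction by the exponential map of the Cartan connection is due to Frances \cite{F12} (see also \cite{MP22}), and the idea of improving a sequence by moving its base points appears in \cite{FM19}. The Gram forms of Section~\ref{Sec7} are Gromov's Gauss map (cf.~\cite{DAG91,PZ14}). The global continuation of the leaves and the isolation argument are the main new ingredients.

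Section~\ref{Sec2} fixes the notation of tractor calculus. In Sections~\ref{Sec3} and~\ref{Sec4} we attach stable points and stable leaves to a divergent sequence. Section~\ref{Sec5} shows that certain conformal Killing fields are tangent to these leaves, and Section~\ref{Sec6} contains the propagation of flatness. In Section~\ref{Sec7} we pass to the full conformal group and return to twistor spinors.

\section{Tractors and conformal Killing fields}\label{Sec2}

We collect here some standard facts (cf.~\cite{BEG94,C08,Kob72}). Throughout, $(M^n,g)$ is a closed connected smooth Lorentzian manifold with $n\geq4$. Its conformal group is $G$, and $\fg$ is the Lie algebra of conformal Killing fields. All our claims descend from the time-orientation cover, so we assume that there is a unit timelike vector field $T$. Lengths and norms refer to the Riemannian metric obtained from $g$ by changing the sign on $T$. For $f\in G$ we write $f^*g=\sigma_f^2g$, so that $\int_M\sigma_f^n=\operatorname{vol}(M)$. The \emph{Gram form} $Q_p(X,Y):=g_p(X,Y)$ on $\fg$ satisfies
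\begin{equation}\label{gram}
Q_{f(p)}(f_*X,f_*Y)=\sigma_f(p)^2\,Q_p(X,Y).
\end{equation}

The standard tractor bundle $\cT\cong\RR\oplus TM\oplus\RR$ has a metric $\langle\cdot,\cdot\rangle$ of signature $(2,n)$ and the connection
\begin{equation}\label{conn}
\nabla_v(\alpha,V,\beta)=\big(v\alpha-g(v,V),\ \nabla_vV+\beta v+\alpha\Rho(v),\ v\beta-\Rho(v,V)\big),
\end{equation}
where $\Rho=\frac1{n-2}\big({\rm Ric}-\frac{\rm scal}{2(n-1)}g\big)$. We set $\xi:=(0,0,1)$, so that $\xi^\perp/\xi\cong TM$. The tractor curvature $\kappa$ annihilates $\xi$ and induces the Weyl tensor $W$ on $\xi^\perp/\xi$. We put
\[
U:=\{p\in M\mid W_p\neq0\}.
\]
An open set is conformally flat if and only if it misses $U$, and then $\kappa$ vanishes on it. Every $f\in G$ acts on $\cT$ by an isometry $F$ which preserves $\nabla$, and $F\xi=\sigma_f^{-1}\xi$. Parallel transport of $\xi$ to the initial point of a curve gives its \emph{development}, a curve of null rays. Every sufficiently short curve of null rays starting at $\xi_p$ is the development of a curve in $M$ of comparable length.

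The adjoint tractor of $X\in\fg$ is denoted by $\bX\in\Gamma(\mathfrak{so}(\cT))$. It is defined by writing the Lie derivative on $\cT$ as $\nabla_X-\bX$. We have
\begin{equation}\label{adj}
\bX\xi\equiv X \bmod \xi,\qquad \nabla_v\bX=\kappa(v,X),
\end{equation}
and the adjoint tractor of $[X,Y]$ is $\kappa(X,Y)-[\bX,\bY]$.

We call a subset of a manifold \emph{thin} if it lies in countably many submanifolds of codimension at least two. If $X\neq0$, then $\bX$ vanishes nowhere. So at a zero of $X$ either $\nabla X$ has rank at least two, or $\nabla X$ vanishes and its derivative has rank at least two. Hence the zero set of $X$ is thin. Note also that two conformal Killing fields which are pointwise proportional on an open set are linearly dependent.

Finally, let $(P(M),\omega)$ be the conformal Cartan geometry. We call the points of $P(M)$ \emph{frames}. The group $G$ acts properly on $P(M)$. A frame $b$ over $p$ identifies $T_pM$ with $\RR^{1,n-1}$, and $\cT_p$ with $\RR\xi^*\oplus\RR^{1,n-1}\oplus\RR\xi$. The \emph{lift} from $b$ of a curve $x(t)$ in $\RR^{1,n-1}$ with $x(0)=0$ is the curve of frames with $\omega(\dot b)=\dot x$. Lifting rays defines the chart $\exp_b$. If $f(b)=b'a$ with $a\in{\rm CO}(1,n-1)$, then
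\begin{equation}\label{equi}
f(b(t))=b'(t)\,a,
\end{equation}
where $b(t)$ is the lift of $x(t)$ from $b$, and $b'(t)$ is the lift of $ax(t)$ from $b'$.

\section{Stable points}\label{Sec3}

We bring here a sequence $(f_k)$ in $G$, which leaves every compact set, into a normal form at suitable points. Let $e_+,e_1,\dots,e_{n-2},e_-$ be a standard null basis of $\RR^{1,n-1}$, and let $H:=e_-^\perp$.

\begin{definition}\label{stable}
A point $p$ is \emph{stable} for $(f_k)$ if there are convergent sequences of frames $b_k\to b$ and $b_k'\to b'$, with $b$ over $p$, such that
\[
f_k(b_k)=b_k'a_k,\qquad a_k=\diag\big(s_k,\sigma_k,\dots,\sigma_k,\sigma_k^2/s_k\big),\qquad s_k\geq\sigma_k,
\]
where $s_k$ has a limit in $(0,\infty]$, and either $\sigma_k\to0$ or $\sigma_k\equiv1$.
\end{definition}

By properness we then have $s_k/\sigma_k\to\infty$. We regard the frames as part of the data of a stable point. The vector $e_-$ defines in the frame $b$ a null tractor $I=(0,\ell,\beta)$ with $\ell\neq0$.

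\begin{lemma}\label{exist}
Every non-empty open subset of $U$ contains a stable point for some subsequence.
\end{lemma}

\begin{proof}
We pass to subsequences freely. Since $\int\sigma_{f_k}^n$ is constant, a small ball in the given set contains points $p_k$ at which $\sigma:=\sigma_{f_k}(p_k)$ is bounded. By the Cartan decomposition of ${\rm O}(2,n)$ there are bounded bases of $\cT_{p_k}$ and $\cT_{f_k(p_k)}$, in which the tractor metric is $2\zeta_1\zeta_4+2\zeta_2\zeta_3+|\zeta_0|^2$ with $\zeta_0\in\RR^{n-2}$, and
\[
F(\zeta_1,\zeta_2,\zeta_0,\zeta_3,\zeta_4)=(A\zeta_1,B\zeta_2,\zeta_0,\zeta_3/B,\zeta_4/A),\qquad A\geq B\geq1,\quad A\to\infty.
\]
We denote the basis vectors by $E_i$, and the unit vectors in the directions of $\xi$ and $F\xi$ by $\zeta$ and~$\eta$. We first move $\zeta$, along a curve of length $O(\varepsilon)$ whose $F$-image is equally short, until some coordinate stays away from zero for both $\zeta$ and $\eta$.

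We have $\eta_4\to0$. If $B$ is bounded and $\eta\not\to\pm E_1$, then no move is needed. In all other cases $\eta_0$ and $\eta_3$ tend to zero as well. We then follow the curve
\[
(t^2\zeta_1,t^2\zeta_2,t\zeta_0,\zeta_3,\zeta_4),\qquad t\geq1,
\]
until one of the first two coordinates has modulus at least $\varepsilon^2$. This curve of null rays has length $O(\varepsilon)$, and the length of its image tends to zero. If now $\zeta_1\not\to0$, then $\eta_1\not\to0$. Otherwise $\zeta_2\not\to0$, and we are done unless $\eta\to\pm E_1$. In that last case we follow $\zeta+t(E_1-(\zeta_4/\zeta_2)E_3)$ up to $|t|=\varepsilon^3$, with $t$ of the sign of $\zeta_1$. The length of the image tends to zero, and at the end $\zeta_1$ and $\eta_1$ both stay away from zero.

The curves are developments of short curves in $M$, and we replace $p_k$ by the endpoint. The factor $\sigma$ is still bounded. The distinguished coordinate is given by a tractor $S$ for which $|S|/|\langle S,\xi\rangle|$ and $|FS|/|\langle FS,\xi\rangle|$ are bounded. Thus $S$ and $FS$ define bounded $1$-jets of metrics in $[g]$, and $f_k$ maps one to a multiple of the other. The Cartan decomposition of the Lorentz group now gives frames and matrices $a_k$ of the required form. A positive limit of $\sigma_k$ can be absorbed in the frames. Finally, $s_k\to0$ would force $W=0$ at the limit point.
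\end{proof}

We write $W=\sum_{j=-2}^2W_j$, where the pull-back by the boost $\diag(t,1,\dots,1,t^{-1})$ multiplies $W_j$ by $t^j$. We say that $W$ is \emph{aligned} with $\ell$ if $W=W_1+W_2$. This condition depends only on the line $\RR\ell$. A Weyl tensor which is aligned with two different lines vanishes.

\begin{lemma}\label{curv}
At a stable point the following holds for all $v,w\in\ell^\perp$.
\begin{enumerate}\itemsep=0pt
\item $\kappa(v,w)I\in\RR I$, and $\kappa(\ell,v)$ induces zero on $I^\perp/I$.
\item If $\sigma_k\to0$, then $\kappa(v,w)$ induces zero on $I^\perp/I$, and $\kappa(v,u)I\in\RR I$ for every $u\in T_pM$. Moreover, $W$ is aligned with $\ell$. If in addition $s_k$ is bounded, then $W=W_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the frames $b_k$ and $b_k'$ the map $F$ is diagonal. Its eigenvalues on $I$, $\xi^*$, $e_i$, $\xi$, $e_+$ are $\sigma_k/s_k$, $\sigma_k$, $1$, $1/\sigma_k$, $s_k/\sigma_k$. Let $\lambda(\cdot)$ denote the eigenvalue of $a_k$ on a tangent vector, or of $F$ on a tractor. Since $\kappa$ is invariant and bounded, the component of $\kappa(u,u')S$ along $S'$ vanishes whenever $\lambda(u)\lambda(u')\lambda(S)/\lambda(S')\to0$. For the four claims about $\kappa$, this quotient is at most $\sigma_k^2/s_k$, $\sigma_k/s_k$, $\sigma_k$ and $\sigma_k$, where we use $\kappa\xi=0$ in the third. For $W_j$ the quotient is $\sigma_k^{2-j}s_k^j$.
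\end{proof}

\section{Stable leaves}\label{Sec4}

In this section we extend stable points to complete null hypersurfaces. Let $\cE$ be the manifold of pairs $(p,\RR I)$, where $I=(0,\ell,\beta)$ is a null tractor at $p$ with $\ell\neq0$. A curve in $\cE$ is \emph{admissible} if $\RR I$ is parallel along it. By \eqref{conn} this means, for a parallel choice of $I$ and the velocity $v$, that
\begin{equation}\label{adm}
v\perp\ell,\qquad \nabla_v\ell=-\beta v,\qquad v\beta=\Rho(v,\ell).
\end{equation}
The admissible directions form a distribution of rank $n-1$ on $\cE$. An integral manifold projects to an immersed umbilic null hypersurface of $M$, and $\RR I$ is determined by its tangent space and its second fundamental form. We use the same letter for both objects. A \emph{leaf} is a connected integral manifold which no admissible curve leaves.

An admissible curve is \emph{horizontal} if $v\perp T$. Along such a curve $|v\,g(\ell,T)|\leq C|v||\ell|$. Hence $\ell$ cannot tend to zero in finite length, and a horizontal curve of finite length has an endpoint in~$\cE$.

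For a point of $\cE$ we choose a frame $b$ in which $I=e_-$. We then transport $I$ along the rays of $\exp_b$ in a small ball of $H$, and call the result the \emph{disc} of that point. The distribution is involutive at the points where $\kappa(v,w)I\in\RR I$ for all $v,w\perp\ell$. By the radial proof of Frobenius' theorem, an open star-shaped part of a disc on which this holds is an integral manifold. By \eqref{equi}, the disc of a stable point consists of stable points with the same $a_k$. So it is an integral manifold.

\begin{lemma}\label{tangent}
Let $L$ be a connected integral manifold on which the conclusion of Lemma~\ref{curv}(1) holds, and let $Y\in\fg$ be tangent to an open part of $L$. Then $\bY I\in\RR I$ on $L$. If $Y$ is spacelike somewhere on $L$, then the endomorphism $\overline{\bY}$ induced on $I^\perp/I$ vanishes nowhere, and $Y$ is spacelike outside a thin subset of $L$.
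\end{lemma}

\begin{proof}
On the open part the flow of $Y$ preserves $L$, hence $\RR I$. So $\bY I\in\RR I$ there. Along an admissible curve we have $\nabla_v(\bY I)=\kappa(v,Y)I$. Modulo $I$ this depends linearly on $g(Y,\ell)=-\langle\bY I,\xi\rangle$, which proves the first claim. Similarly, $\nabla_v\overline{\bY}$ depends linearly on $Y\bmod\ell$, and thus on $\overline{\bY}$. So $\overline{\bY}$ vanishes nowhere if it is non-zero once. Now $\overline{\bY}$ encodes the $2$-jet of the conformal Killing field $Y\bmod\ell$ on the local space of null generators of $L$, which has dimension $n-2\geq2$. The rank argument of Section~\ref{Sec2} shows that its zero set is thin.
\end{proof}

\begin{lemma}\label{complete}
Let $p$ be stable. Assume that $\sigma_k\to0$, or that all $f_k$ fix some $Z\in\fg$ with $Q_p(Z,Z)\neq0$. Then $(p,\RR I)$ lies on a leaf. Outside a thin subset, this leaf consists of stable points with the same $a_k$.
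\end{lemma}

\begin{proof}
First let $\sigma_k\to0$, and put $\Delta:=\RR I\oplus\RR\xi^*$. The null lines in $I^\perp$ which are not in $\Delta$ form the affine chart $H$. If the development of an admissible curve avoids $\Delta$, it is therefore a curve $x(t)$ in $H$. Its lifts from $b_k$ converge, and $a_kx(t)\to0$. By \eqref{equi} all points of the curve are stable, with the same $b'$. The lines in $\Delta$ have codimension $n-2\geq2$, so every admissible curve from $p$ is a limit of such curves. Thus the conclusions of Lemma~\ref{curv} hold along all of them, and their endpoints form a leaf. By Lemma~\ref{curv}(2) the transport of $\Delta$ is locally independent of the path. Hence the points with $\xi\in\Delta$ form a thin set.

Now let $\sigma_k\equiv1$. Then $s_k\to\infty$, and since $Z=f_{k*}Z$ is bounded, $Z\perp\ell$ at every stable point with these $a_k$. Let $\Lambda$ be the closed set of all pairs $(b,b')$ which occur in Definition~\ref{stable} with the given $a_k$. A pair of frames determines the tractor $I$, the tractor $I^+$ given by $e_+$ in $b'$, and an isometry $\Phi\colon I^\perp/I\to(I^+)^\perp/I^+$ which matches the rays of $\xi$. Membership in $\Lambda$ depends only on these data. Indeed, two pairs with the same data differ by elements $(ru,ru^+)$ of the structure group, where $r$ commutes with $a_k$, and $a_kua_k^{-1}\to1$, $a_k^{-1}u^+a_k\to1$.

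Let $\gamma$ be an admissible curve from $p$ on which $g(Z,Z)\neq0$. Let $\gamma^+$ be the horizontal curve for $I^+$ whose development modulo $I^+$ corresponds under $\Phi$ to that of $\gamma$ modulo $I$. We transport the data along $(\gamma,\gamma^+)$. Near a parameter at which they belong to $\Lambda$, the two developments are $x(t)+v(t)e_-$ and $x(t)+u(t)e_+$ with $x(t)\perp e_\pm$. Applying \eqref{equi} to $x+ve_-+s_k^{-1}ue_+$ shows that the data stay in $\Lambda$ nearby. As $\Lambda$ is closed, they do so for as long as $\gamma^+$ exists. By \eqref{gram},
\[
|\dot\gamma^+|^2=g(\dot\gamma,\dot\gamma)\,Q_{\gamma^+}(Z,Z)/Q_\gamma(Z,Z),
\]
which is bounded. So $\gamma^+$ exists on the whole interval, and all points of $\gamma$ are stable.

It remains to cross the zeros of $g(Z,Z)$. In the disc of a point already reached, follow each ray up to its first zero. This gives an open star-shaped integral manifold of stable points. The differential equation in the proof of Lemma~\ref{tangent} shows that $\overline{\bZ}\neq0$ at these first zeros. By the same rank argument they form a thin set, so almost no ray meets one. Hence the whole disc is an integral manifold, and by Lemma~\ref{tangent} its points are stable outside a thin set. Discs can be taken of uniform size along any compact admissible curve, and the claim follows.
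\end{proof}

In a small flow box of $T$, a piece of a leaf is a graph over the base. We call it a \emph{plaque}.

\begin{lemma}\label{order}
Let $\cL\subset\cE$ be the closure of a union of leaves as in Lemma~\ref{complete}, all for the same sequence $(f_k)$. Then $\cL$ is a union of leaves. Of two different plaques of $\cL$ over the same connected base, one lies above the other, and they meet at most in a thin set.
\end{lemma}

\begin{proof}
Involutivity and invariance under admissible curves pass to the closure. This gives the first claim. Suppose that two plaques meet transversally. Then so do two of the original leaves, and their intersection contains a point which is stable on both. The approximating hypersurfaces $\exp_{b_k}(H)$ meet at an angle bounded from below. At a common point, $Df_k$ has norm comparable to $s_k$, but it is $O(\sigma_k)$ on both tangent spaces. This contradicts $s_k/\sigma_k\to\infty$.

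So two plaques are tangent wherever they meet. If they are different, their tractors at such a point can be scaled to differ by a non-zero multiple of $\xi$. By \eqref{adm} the Hessian of the difference of the two graphs has rank at least $n-2$ there. The zero set of this difference is therefore thin, and its sign is constant.
\end{proof}

\section{Conformal Killing fields along stable leaves}\label{Sec5}

We discuss now when a conformal Killing field is tangent to the stable leaves. For $X\in\fg$ we use the function
\[
\psi_X:=\tr\big((W(\cdot,X)X)^2\big),\qquad \psi_{f_*X}\circ f=\psi_X .
\]
If $W$ is aligned with $\ell$ and $X\perp\ell$, then $W(\cdot,X)X$ is nilpotent and $\psi_X=0$. If $W=W_2\neq0$, then $\psi_X$ is a positive multiple of $g(X,\ell)^4$.

\begin{lemma}\label{cover}
Let $p$ be stable with $\sigma_k\to0$, and let $L$ be its leaf. If $\psi_X\circ f_k=\psi_X$ for all $k$ and $\psi_X(p)\neq0$, then $X$ is everywhere transversal to $L$, and the images of $L$ under the flow of $X$ cover $M$.
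\end{lemma}

\begin{proof}
In the first part of the proof of Lemma~\ref{complete}, the $f_k$-images of the approximating curves shrink to a point. So $\psi_X$ is constant on $L$. On $L$, and on all its images under the flow, $W$ is aligned with $\ell$ and $\psi_X=\psi_X(p)$. By compactness, $|g(X,\ell)|\geq c|\ell|$ there with $c>0$.

The quotient $|\beta|/|\ell|$ is bounded on these leaves as well. Otherwise, by \eqref{adm}, arbitrarily short horizontal curves would turn $\RR\ell$ by a definite angle. At a limit point $W$ would be aligned with two lines, although $\psi_X\neq0$. Hence the leaves have plaques of uniform size, and $X$ is uniformly transversal to them. Their union contains a ball of fixed radius around each of its points, so it is~$M$.
\end{proof}

\begin{proposition}\label{fixed}
If all $f_k$ fix $Z\in\fg$, then $Z\perp\ell$ at every stable point $p\in U$.
\end{proposition}

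\begin{proof}
Suppose not. Since $Z$ is bounded, so is $s_k$, and thus $\sigma_k\to0$. By Lemma~\ref{curv} we have $W=W_2$ at $p$, so that $\psi_Z(p)\neq0$ and Lemma~\ref{cover} applies to $Z$.

We claim that no admissible curve from $p$ reaches a point with $\xi\in\Delta$. Before the first such point the curve has a development $x(t)$ in $H$. Let $\hat\xi(t)$ be the multiple of $\xi$ given by the lifted frame $b(t)$. Its parallel transport to $p$ is $\hat\xi(0)+x-\frac12\langle x,x\rangle\xi^*$, so $|\hat\xi(t)|\to\infty$. The $e_+$-component of $Z$ in $b(t)$ is $\pm\langle\bZ\hat\xi,I\rangle$, and by transversality it is unbounded. On the other hand, its product with $\lim s_k$ is the $e_+$-component of $Z$ in the fixed frame $b'$. This proves the claim.

So every point of the leaf is stable. As $a_k$ is bounded, \eqref{equi} gives $\sigma_{f_k}\to0$ uniformly near each of these points. The flow of $Z$ commutes with $f_k$, and by Lemma~\ref{cover} we get $\sigma_{f_k}\to0$ uniformly on $M$. This is impossible.
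\end{proof}

We also need a version for fields which are sheared rather than fixed.

\begin{definition}
A \emph{shear} of $X\in\fg$ is a triple $(f,\fa,Z)$ of the following kind. The subspace $\fa\subset\fg$ satisfies $[X,\fa]\subset\fa$, and the adjoint tractors of its elements are everywhere nilpotent. The map $f\in G$ fixes every element of $\fa$, and $f_*X=X+Z$ with $0\neq Z\in\fa$.
\end{definition}

Note that the relations $f_*X=X+Z$ and $f_*Z=Z$ already imply that $\bZ$ is nilpotent. In fact, $(\bX-k\bZ)(p)$ is conjugate to $\bX(f^k(p))$, so its eigenvalues are bounded in $k$.

\begin{proposition}\label{shear}
Let $(f,\fa,Z)$ be a shear of $X$. Let $p\in U$ be stable for a subsequence of $(f^k)$, with $Q_p(Z,Z)\neq0$. Then $X\perp\ell$ at $p$.
\end{proposition}

\begin{proof}
By \eqref{gram}, applied to $X-kZ$, we have $\sigma_{f^k}\to0$ uniformly near $p$. So $W$ is aligned with $\ell$, and $p$ lies on a leaf $L$. By Proposition~\ref{fixed} and Lemma~\ref{tangent}, all elements of $\fa$ are tangent to $L$. Their tractors are nilpotent, so they annihilate $I$.

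Suppose that $\theta(X)\neq0$, where $\theta:=g_p(\ell,\cdot)$. The covector $\theta_k:=f^k_*\theta$ satisfies $\theta_k(X)=\theta(X-kZ)=\theta(X)$. So $|\theta_k|$ is bounded from below. The leading part $W_1$ is the product of $\theta$ with a $(2,1)$-tensor on $\ell^\perp/\ell$, and $f^k$ scales this Euclidean space by $\sigma_{f^k}(p)$. Hence
\[
|W|(f^k(p))\geq c\,|W_1|(p)\,|\theta_k|/\sigma_{f^k}(p),
\]
which forces $W_1(p)=0$. It follows that $\psi_X(p)\neq0$. Moreover, $\psi_X\circ f^k=\psi_{X-kZ}$ is a bounded polynomial in $k$, so $\psi_X$ is $f$-invariant. Thus Lemma~\ref{cover} applies.

Put $I':=\bX I\in I^\perp$. By transversality, $\langle I',\xi\rangle\neq0$ on $L$. The tractor of $[Z,X]\in\fa$ annihilates~$I$, and $\kappa(Z,X)I\in\RR I$ by Lemma~\ref{curv}(2). Therefore $\overline{\bZ}I'=0$. If $Z$ were proportional to $\ell$ at a point of $L$, then the nilpotent endomorphism $\overline{\bZ}$ would annihilate the Lorentzian plane spanned by $\xi$ and $I'$ in $I^\perp/I\cong\RR^{1,n-1}$. It would then vanish, against Lemma~\ref{tangent}. So $Z$ is spacelike on all of $L$.

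The flow of $X$ normalises $\fa$. By Lemma~\ref{cover}, the form $Q|_\fa$ therefore vanishes nowhere on $M$. Then $f$ preserves the metric $g/\big|Q|_\fa\big|$, which contradicts $\sigma_{f^k}(p)\to0$.
\end{proof}

\section{The propagation of conformal flatness}\label{Sec6}

We come to the central step. A point is called \emph{flat} if $\kappa$ vanishes there to infinite order, and a leaf is flat if all its points are. We say that $\bX(p)$ is of \emph{timelike type} if $\langle\bX\zeta,\bX\zeta\rangle<0$ for some null tractor $\zeta$ at $p$. This is an open condition. It holds where $X$ is timelike, and by \eqref{adj} it persists along curves of flat points.

\begin{lemma}\label{isolated}
Let $\cL$ be as in Lemma~\ref{order}, and assume that $\bX I\in\RR I$ on $\cL$. Let $L\subset\cL$ be a flat leaf on which $\bX$ is of timelike type. Then no plaque of $L$ is a limit of other plaques of $\cL$.
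\end{lemma}

\begin{proof}
Suppose that plaques $L_j$ accumulate on a plaque through $(p,\RR I)$. We may assume that they all lie on the same side of it. Let $(p_j,\RR I_j)$ be the point of $L_j$ on the $T$-orbit of $p$, and let $\varepsilon_j>0$ be its distance from $(p,\RR I)$ in $\cE$. We identify the tractor spaces along short $T$-orbits by parallel transport, and we normalise $I_j$ to lie in an affine hyperplane through $I$ transversal to $\RR I$. For a subsequence,
\[
I_j=I+\varepsilon_jI'+o(\varepsilon_j),\qquad \langle I,I'\rangle=0,\qquad \langle I,I_j\rangle=-\tfrac12\varepsilon_j^2\big(\langle I',I'\rangle+o(1)\big).
\]
The equation $\langle I_j,\xi\rangle=0$ at $p_j$ shows that the height of $L_j$ above $L$ is
\begin{equation}\label{height}
-\varepsilon_j\,\frac{\langle I',\xi\rangle}{g(T,\ell)}+o(\varepsilon_j).
\end{equation}
In particular $I'\neq0$, and thus $I'\notin\RR I$. Since $\kappa$ vanishes on $L$, formula \eqref{height} remains valid along any admissible curve from $p$, with $I$ and $I'$ parallel. By Lemma~\ref{order}, the function $\langle I',\xi\rangle$ cannot change its sign along such curves.

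Write $\bX I=aI$ and $\bX I_j=a_jI_j$. As $p$ is flat, \eqref{adj} gives $\bX(p_j)=\bX(p)+O(\varepsilon_j^r)$ for every $r$. Eigenvalues depend H\"older continuously on the matrix, so also $a_j=a+O(\varepsilon_j^r)$ for every $r$. Hence
\begin{equation}\label{eigen}
(\bX(p)-a)I_j=O(\varepsilon_j^3)\qquad\text{and}\qquad \bX I'=aI'.
\end{equation}

Assume first that $\langle I',I'\rangle\leq0$. Then $\bX$ is scalar on the negative semidefinite plane spanned by $I$ and $I'$. For any null tractor $\zeta$, this plane contains some $S\neq0$ with $S\perp\zeta$, and then $\bX\zeta\perp S$. If $S\in\RR\zeta$, then $\bX\zeta$ is null. Otherwise $\bX\zeta$ is orthogonal to a non-zero causal vector in $\zeta^\perp/\zeta$. In both cases $\langle\bX\zeta,\bX\zeta\rangle\geq0$, against our assumption.

So $\langle I',I'\rangle>0$, and then $a=0$ because $\bX$ is skew. If $\overline{\bX}=0$, then $\bX=I\wedge S$ with $S\in I^\perp\setminus\RR I$. In that case \eqref{eigen} gives $\langle I,I_j\rangle=O(\varepsilon_j^3)$, which contradicts $\langle I',I'\rangle>0$. Therefore $\overline{\bX}$ defines a non-zero conformal Killing field $\bar X$ on the round sphere $S^{n-2}$ of null lines in $I^\perp/I$.

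The spacelike vector $I'$ defines a function on $S^{n-2}$ which changes its sign. We start from a point of the plaque where both $\bar X$ and this function are non-zero. In $S^{n-2}$ we choose a path from there to a point of the opposite sign, which avoids the thin zero set of $\bar X$. Let $\gamma$ be the horizontal curve in $L$ whose development modulo $I$ is this path. Since $\bX$ is parallel along $L$, the speed of $\gamma$ is the speed of the path multiplied by
\[
\sqrt{g(X,X)}\,/\,|\bar X|.
\]
This factor is bounded, because $M$ is compact. So $\gamma$ exists up to the end of the path, and $\langle I',\xi\rangle$ changes its sign along $\gamma$. This is a contradiction.
\end{proof}

\begin{proposition}\label{flat}
Let $(f_k)$ leave every compact subset of $G$ and fix $Z\in\fg$. Let $X\in\fg$ be timelike at a point $p_0$ with $Q_{p_0}(Z,Z)\neq0$. Assume that $X\perp\ell$ at every point $p\in U$ with $Q_p(Z,Z)\neq0$ which is stable for some subsequence. Then $M$ is conformally flat.
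\end{proposition}

\begin{proof}
By Lemma~\ref{exist} and a diagonal argument, we may assume that stable points are dense in $U\cap\{g(Z,Z)\neq0\}$. Let $\cL$ be the closure of the union of their leaves, and let $J\subset M$ be the closure of its projection. By the hypothesis, Proposition~\ref{fixed} and Lemma~\ref{tangent}, the line $\RR I$ is an eigenline of $\bX$ and of $\bZ$ on $\cL$. In particular, $p_0\notin J$. As $\RR\xi$ is an eigenline of $\bZ$ only at the zeros of $Z$, the set $\cL$ is compact over compact subsets of $M':=\{Z\neq0\}$. The set $M'$ is connected and dense.

Let $N$ be the closed set on which $g(Z,Z)$ vanishes to infinite order. Then $M\setminus(J\cup N)$ is conformally flat. A flat point belongs to $N$ if and only if $\langle\bZ\zeta,\bZ\zeta\rangle=0$ for all null tractors $\zeta$, because the Taylor series of $g(Z,Z)$ is then that of the flat model. Hence a curve of flat points which starts outside $N$ never reaches $N$.

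\emph{Step 1.} Suppose that a plaque of $\cL$ outside $N$ is isolated from one side, say from below. We show that its leaf $L$ is flat. By continuation of nearby plaques and Lemma~\ref{order}, every plaque of $L$ is isolated from below. Near a point of $L$ in $M'$, the plaques below it either are absent or have a highest member, which touches $L$ only in a thin set. So $L$ lies in the closure of $M\setminus J$. An admissible curve from the given plaque therefore consists of flat points until it reaches $N$, and this never happens.

\emph{Step 2.} Let $z\in M'\setminus N$ be a boundary point of $J$ at which $\bX$ is of timelike type. We show that $J$ is a finite union of plaques near $z$. Take a small flow box around $z$ in $M'\setminus N$ on which $\bX$ is of timelike type. Choose $z'\notin J$ close to $z$, and a closed $T$-segment through $z'$ which meets all plaques passing close to $z$. The plaques meeting this segment form a compact set $\cP$, which is totally ordered by Lemma~\ref{order}.

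The members of $\cP$ which lie on flat leaves form a closed subset. By Lemma~\ref{isolated} they are isolated, so there are finitely many. There is at least one, since the lowest plaque above $z'$, or the highest one below $z'$, is isolated from one side. Finally, an isolated plaque which is not the largest member of $\cP$ has a successor. The successor is isolated from below, so its leaf is flat by Step~1. The same holds for predecessors. Hence $\cP$ is finite.

\emph{Step 3.} Let $\Omega$ be the set of points in $M'\setminus N$ at which $\bX$ is of timelike type and near which $J$ is nowhere dense. It is open and conformally flat, and it contains $p_0$. Consider a smooth curve in $M'$ which lies in $\Omega$, except possibly for its endpoint $z$. It is a curve of flat points. So $z\notin N$, and $\bX(z)$ is of timelike type. Moreover, $z$ is not an interior point of $J$. Step~2 shows that $z\in\Omega$. Thus $\Omega=M'$, and $W=0$ on $M$.
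\end{proof}

We apply Proposition~\ref{flat} once with $Z=X$ and Proposition~\ref{fixed}, and once with $f_k=f^k$ and Proposition~\ref{shear}. This gives the following.

\begin{proposition}\label{compact}
Let $M$ be not conformally flat, and let $X\in\fg$ be timelike at some point.
\begin{enumerate}\itemsep=0pt
\item The stabiliser $G_X=\{f\in G\mid f_*X=X\}$ is compact.
\item If $(f,\fa,Z)$ is a shear of $X$, then $g(Z,Z)=0$ wherever $X$ is timelike.
\end{enumerate}
\end{proposition}

\section{The full conformal group}\label{Sec7}

It remains to construct a $G$-invariant metric. Up to Theorem~\ref{Main} we keep the assumptions of Proposition~\ref{compact}. Let $K$ be a maximal torus of $G_X$, with Lie algebra $\ft$. Then $X\in\ft$, and the centraliser of $K$ in $G$ is compact with identity component $K$. So $K$ is a maximal torus of the identity component $G^0$. Maximal tori are conjugate, hence $G=G^0\cdot N_G(K)$. The normaliser $N_G(K)$ acts on $\ft$, with compact kernel, through a group $\Gamma$ of automorphisms of the integral lattice.

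Let $\ft_1\subset\ft$ be the common kernel of all linear forms whose $\Gamma$-orbit is bounded. Then $\Gamma$ acts on $\ft/\ft_1$ as a bounded group, so it acts on $\ft_1$ with determinant $\pm1$. We also use the bounded bilinear forms $B_p(Y,Y'):=\tr(\bY\bY')(p)$ on $\fg$, which satisfy $B_{f(p)}(f_*Y,f_*Y')=B_p(Y,Y')$.

\begin{lemma}\label{free}
If $0\neq Y\in\ft$ vanishes at $p$, then $B_p(Y,Y)<0$ and $Y\notin\ft_1$.
\end{lemma}

\begin{proof}
Computing with a $K$-invariant metric, we find $B_p(Y,Y)=\tr(\nabla Y)^2$, where $\nabla Y$ is a non-zero infinitesimal rotation. A torus action on a closed manifold has only finitely many isotropy algebras and isotropy weights. So $|Y|^2\leq-C\,B_p(Y,Y)$ for all such pairs $(Y,p)$, and $\Gamma Y$ is bounded. Hence the linear form $B_p(\cdot,Y)$ has a bounded orbit, and it does not vanish on~$Y$.
\end{proof}

In particular, $Q_p$ vanishes on no $2$-plane of $\ft_1$.

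\begin{lemma}\label{unip}
Let $f\in G$ act on a subspace $\fk\subset\fg$ by $e^D$ with $D$ nilpotent. Let $Y\in\fk$ satisfy $D^3Y=0$, and assume that no $Q_p$ vanishes on $\ker D+\RR DY$. Then every $Q_p|_\fk$ is $D$-invariant. In particular, $f$ preserves $g/\big|Q|_\fk\big|$ for any Euclidean norm on $S^2\fk^*$.
\end{lemma}

\begin{proof}
Otherwise $Q_p(e^{-kD}\cdot,e^{-kD}\cdot)$ is a non-constant polynomial in $k$ for some $p$. Its leading coefficient $R$ is $D$-invariant and has the form $R=S(D\cdot,\cdot)+S(\cdot,D\cdot)$ with $S$ symmetric. By \eqref{gram}, $R$ is a multiple of $Q_y|_\fk$, where $y$ is a limit point of $f^k(p)$.

The formula for $R$ shows that it vanishes on $\ker D$, and invariance gives $R(\ker D,DY)=0$. The formula also gives $R(DY,DY)=2R(Y,D^2Y)$, while invariance gives $R(DY,DY)=-R(Y,D^2Y)$. So $R$ vanishes on $\ker D+\RR DY$, which is excluded.
\end{proof}

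\begin{lemma}\label{normaliser}
The group $N_G(K)$ is inessential.
\end{lemma}

\begin{proof}
(1) Assume that some $f\in N_G(K)$ has an eigenvalue on $\ft$ off the unit circle. Its expanding and contracting subspaces $\ft_+$ and $\ft_-$ are non-zero and lie in $\ft_1$. By Lemma~\ref{free}, $Df^k$ expands one vector and contracts another at a uniform exponential rate at every point. So the quotient of the first two singular values of $Df^k$ grows exponentially, uniformly on $M$, and so does that of the last two. Such gaps are equivalent to a dominated splitting \cite[Theorem~A]{BG09}. Here it is a continuous invariant splitting of $TM$ into two null lines and their orthogonal complement.

We decompose $W=\sum W_j$ with respect to this splitting. Where $W_j\neq0$ for some $j\neq0$, the boundedness of $W$ forces $\sigma_{f^k}\to\infty$ in one of the two time directions. This cannot happen on an open set, so $W=W_0$. For $p\in U$ it follows that $\sigma_{f^k}(p)$ is bounded from below for $k\in\mathbb Z$. By \eqref{gram} the $f$-orbit of $Q_p|_\ft$ is bounded, and hence $Q_p$ vanishes on $\ft_+$ and on $\ft_-$. By Lemma~\ref{free} these spaces are lines, spanned by eigenvectors $Y_\pm$. The product of their eigenvalues is $\pm1$.

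Let $C$ be the set on which both $Y_+$ and $Y_-$ are null. It is non-empty, compact, and invariant under $f$ and $K$. Near $C$ we have the invariant metric $g_1:=g/|g(Y_+,Y_-)|$. The $g_1$-exponential image of all short vectors over $C$ which are orthogonal to $Y_\pm$ is a compact $f$-invariant neighbourhood of $C$. The functions $g_1(Y_\pm,Y_\pm)$ are bounded on it, and $f$ multiplies them by positive constants different from $1$. So they vanish there. Thus $C$ is open, and $C=M$.

Now $\ft_1$ embeds in each tangent space as a Lorentzian subspace. Therefore $\det(Q|_{\ft_1})$ has no zeros, and $N_G(K)$ preserves the metric $|\det(Q|_{\ft_1})|^{-1/\dim\ft_1}g$.

(2) In the other case all eigenvalues of elements of $\Gamma$ are roots of unity. The congruence subgroup of level $3$ then consists of unipotent elements. If it is trivial, $N_G(K)$ is compact. Otherwise let $f$ act as $e^D$ with $D\neq0$, and note that $\im D\subset\ft_1$.

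Suppose that $D$ has rank one. Since $G_X$ is compact, $Z:=DX$ is non-zero, and $(f,\RR Z,Z)$ is a shear of $X$. So $Z$ is null at any point $p$ where $X$ is timelike. For one sign of $k$, the vectors $X-kZ$ are timelike at $p$, and
\[
|Q_p(X-kZ,X-kZ)|\,/\,|Q_p(X-kZ,Z)|\to\infty .
\]
This quotient equals $|g(X,X)|/|g(X,Z)|$ at $f^k(p)$. But the latter is bounded, because there $X$ is timelike of bounded norm, and $Z$ is null with norm bounded from below by Lemma~\ref{free}.

So $D$ has rank at least two. If $D^2=0$ we put $Y=0$, and otherwise we choose $Y$ with $D^2Y\neq0=D^3Y$. In both cases $\ker D+\RR DY$ contains a $2$-plane of $\ft_1$. By Lemma~\ref{unip}, the metric $g/\big|Q|_\ft\big|$ is preserved by a subgroup of finite index in $N_G(K)$. Averaging finishes the proof.
\end{proof}

\begin{proposition}\label{full}
The group $G$ is inessential.
\end{proposition}

\begin{proof}
Let $\mathcal S\subset S^2\fg^*$ be the span of all $Q_p$. By \eqref{gram}, $G$ acts on $\mathcal S$, and inessential subgroups act as bounded groups. In particular, an inessential one-parameter group which is unipotent on $\fg$ acts trivially on $\mathcal S$.

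The zero weight space of $\ft$ in $\fg\otimes\mathbb C$ is $\ft\otimes\mathbb C$. Let $Y+iY'$ be any root vector, with root $\alpha\neq0$, and put $Z:=[Y,Y']\in\ft$. If $\alpha(X)=0$, then $Y$, $Y'$ and $Z$ lie in the Lie algebra of the compact group $G_X$ and span a copy of $\mathfrak{su}(2)$. Whenever they do not span $\mathfrak{su}(2)$, we thus have $\alpha(X)\neq0$, and one of three cases occurs.

(1) Let $Z=0$, and let $\fa$ be the span of $Y$ and $Y'$. Since $[X,\fa]=\fa$, every non-zero element of $\fa$ belongs to a shear of $X$ with $f\in\exp\fa$. By Proposition~\ref{compact}, $Q|_\fa$ vanishes on an open set. Then $Y$ and $Y'$ are pointwise proportional there, which is impossible.

(2) Let $Z\neq0$ and $\alpha(Z)=0$. The flow of $Y$ fixes $Z$ and maps $Y'$ to $Y'\pm tZ$. Since $B$ is bounded, we get $B(Z,Z)=0$, and by Lemma~\ref{free} the field $Z$ has no zeros. If $Q_p$ vanished on the span of $Y,Y',Z$, then two fields $Y-cZ$ and $Y'-c'Z$ would vanish at $p$, and so would their bracket $Z$. Hence Lemma~\ref{unip} applies to the flow of $Y$ on the span of $X,Y,Y',Z$, with $X$ as the distinguished vector. The same holds for $Y'$. So $Y$ and $Y'$ act trivially on $\mathcal S$, and no $Q_p$ is zero.

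(3) Let $Y,Y',Z$ span $\mathfrak{sl}(2,\RR)$. Pecastaing \cite{P18} proved that a closed connected smooth Lorentzian manifold of dimension at least three is conformally flat if a connected group locally isomorphic to ${\rm SL}(2,\RR)$ acts on it essentially. So our subalgebra consists of Killing fields of a metric in $[g]$, and it acts trivially on $\mathcal S$. On it, $Q_p$ is a multiple of the Killing form. Its non-zero nilpotent elements are therefore null Killing fields, and these have no zeros. If $Q_p$ were zero, the isotropy algebra of $p$ in $\mathfrak{sl}(2,\RR)$ would have dimension at least two and would contain such an element. So again no $Q_p$ is zero.

If neither (2) nor (3) occurs, then all root vectors are of type $\mathfrak{su}(2)$. In this case $\fg$ is a compact Lie algebra with centre in $\ft$, and $G^0$ is compact. We average the metric of Lemma~\ref{normaliser} over $G^0$.

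Otherwise the same reasoning applies to the image of $G^0$ in ${\rm GL}(\mathcal S)$, which is therefore compact. With Lemma~\ref{normaliser} we see that $G=G^0\cdot N_G(K)$ acts on $\mathcal S$ as a bounded group. It preserves a Euclidean norm $\|\cdot\|$ on $\mathcal S$. Since $Q$ vanishes nowhere, $g/\|Q\|$ is a smooth $G$-invariant metric.
\end{proof}

We can now state the main result.

\begin{theorem}\label{Main}
Let $(M^n,g)$, $n\geq4$, be a closed connected smooth Lorentzian manifold which is not conformally flat. Assume that there is a conformal Killing vector field $X$ such that
\begin{enumerate}\itemsep=0pt
\item $X$ is timelike in at least one point, or
\item $g(X,X)\equiv0$, and $X^\flat\wedge dX^\flat$ does not vanish identically.
\end{enumerate}
Then the full conformal group of $(M,g)$ preserves a smooth metric in the conformal class. In the first case, the group of conformal transformations preserving $X$ is compact.
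\end{theorem}

\begin{proof}
The first case is given by Propositions~\ref{compact} and~\ref{full}. In the second case we may assume that no element of $\fg$ is timelike anywhere. Off the zeros of $X$ we choose a local metric for which $X$ is Killing. Then ${\rm Ric}(X,X)=g(\nabla X,\nabla X)$, and this is the square norm of the twist of $X$ on $X^\perp/X$. We get
\[
\tr\bX^2=-g(\nabla X,\nabla X)-4\Rho(X,X)=-\tfrac{n+2}{n-2}\,g(\nabla X,\nabla X).
\]
So $\tr\bX^2$ does not vanish identically.

For $f\in G$ the fields $X$ and $f_*X$ are null, and no linear combination is timelike. Hence $f_*X=cX$ with a constant $c$, and comparing the maxima of $|\tr\bX^2|$ gives $c=\pm1$. If $G$ is not compact, a divergent sequence therefore fixes $X$. By Lemma~\ref{exist} and Proposition~\ref{fixed}, $X$ is then tangent to null hypersurfaces through a dense subset of $U$. Its twist vanishes along them, so $\tr\bX^2=0$ on $\overline U$. Off $\overline U$ this function is locally constant by \eqref{adj}. It vanishes identically, which is a contradiction. Thus $G$ is compact, and so it is inessential.
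\end{proof}

The Dirac current $V_\varphi$ of a twistor spinor $\varphi\neq0$ is a causal conformal Killing field (cf.~\cite{L09}). Let us say that $\varphi$ is of \emph{Brinkmann type} if $V_\varphi$ is null and hypersurface orthogonal off its zero set. In every other case $V_\varphi$ satisfies one of the conditions of Theorem~\ref{Main}.

\begin{corollary}
Let $(M^n,g)$, $n\geq4$, be a closed connected smooth Lorentzian spin manifold with a twistor spinor which is not of Brinkmann type. If the conformal group of $(M,g)$ is essential, then $(M,g)$ is conformally flat.
\end{corollary}

\begin{remark}
The conformal group in Theorem~\ref{Main} need not be compact. An example is the product of a flat Lorentzian $2$-torus admitting an Anosov isometry with a closed Riemannian manifold which is not flat. The flat case has to be excluded, as the Einstein universe shows. Closedness is needed as well, since a conformally curved Cahen--Wallach space has both an essential homothety and a somewhere timelike Killing field.

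We do not prove the Lichnerowicz conjecture in full. By Theorem~\ref{Main}, a smooth counterexample of dimension $n\geq4$ could only carry conformal Killing fields with $g(X,X)\geq0$ everywhere. Lemma~\ref{isolated} has no analogue for such fields. For instance, the generator of the geodesic flow of a closed hyperbolic surface is a spacelike Killing field of an anti-de Sitter metric, and it is tangent to a whole foliation by stable leaves.
\end{remark}

\end{document}
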